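\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.6cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem*{TheoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\CP}{\mathcal P}
\newcommand{\CS}{\mathcal S}
\newcommand{\CV}{\mathcal V}
\newcommand{\mob}{\boldsymbol\mu}
\newcommand{\fr}{\mathfrak}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}

\title{M\"obius disjointness on short intervals for unipotent flows}
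\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study M\"obius disjointness for horocycle flows when the initial point may change from one short interval to the next. For every unipotent flow $(u_t)$ on a compact quotient $X$ of a semisimple Lie group and every $f\in C(X)$, we prove that
$$\frac1N\sum_{n=1}^N\ \sup_{x\in X}\Big|\frac1H\sum_{h=1}^H\mob(n+h)f(u_hx)\Big|$$
tends to zero as $H\to\infty$, uniformly in $N\ge H$. We also prove Sarnak's conjecture for every uniquely ergodic model of a horocycle map. This answers a question of El Abdalaoui, Ku\l aga-Przymus, Lema\'nczyk and de la Rue.

The main tool is a variant of K\'atai's orthogonality criterion in which the dilates of the sequence may correlate, as long as their correlations are stable under passing from the integers to the real line. Ratner's theorem provides the stability, and the Matom\"aki--Radziwi\l\l{} method controls the correlations that remain.
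\end{abstract}

\maketitle

\section{Introduction}

\subsection{History}

Sarnak's conjecture \cite{Sarnak} predicts that
\begin{equation}\label{eq:sarnak}
\lim_{N\to\infty}\frac1N\sum_{n=1}^N\mob(n)f(T^nx)=0
\end{equation}
for every topological dynamical system $(X,T)$ of zero entropy, every $f\in C(X)$ and every $x\in X$. Here $\mob$ is the M\"obius function. Many known cases rest on a criterion of K\'atai \cite{Katai}, found independently by Bourgain, Sarnak and Ziegler \cite{BSZ}. It says that a bounded sequence $a(n)$ is orthogonal to all bounded multiplicative functions if $a(pn)$ and $a(qn)$ are orthogonal for all large distinct primes $p,q$. It was used in \cite{BSZ} to treat the horocycle flow, which is the action of $u_t=\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ on a quotient of $\SL_2(\R)$ by a lattice.

\begin{TheoremA}[\cite{BSZ}]
Let $\Gamma$ be a cocompact lattice in $\SL_2(\R)$ and let $X=\SL_2(\R)/\Gamma$. Then \eqref{eq:sarnak} holds with $T=u_1$ for all $f\in C(X)$ and $x\in X$.
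\end{TheoremA}

Non-uniform lattices are also covered in \cite{BSZ}, and Peckner \cite{Peckner} extended the result to general homogeneous spaces.

Statement \eqref{eq:sarnak} is topological, and it does not automatically pass between measure-theoretically isomorphic systems. El Abdalaoui, Ku\l aga-Przymus, Lema\'nczyk and de la Rue \cite{AKLR} showed that it holds in \emph{all} uniquely ergodic models of an ergodic system exactly when one model satisfies a short-interval form of \eqref{eq:sarnak}. They call this form the strong MOMO property. For the one-point system it is the theorem of Matom\"aki and Radziwi\l\l{} \cite{MR}. The property is known when large prime powers of the system are disjoint, or asymptotically so \cite{ALR}. This covers ergodic nilsystems \cite{FFKL} and non-trivial smooth time changes of horocycle flows \cite{FF,KLU}.

Horocycle flows themselves escape this method, because the geodesic flow makes all the maps $u_p$ isomorphic. Whether they have the strong MOMO property is asked in \cite{AKLR}; see also \cite{FKL,KLU}. To our knowledge the question has remained open. Its analogue for logarithmic averages follows from the work of Frantzikinakis and Host \cite{FH}. For Ces\`aro averages, the two-point Chowla theorem announced in \cite{OpenAI} handles systems with singular spectrum, but horocycle flows have Lebesgue spectrum.

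\subsection{Disjointness on short intervals}

We call a multiplicative function $g\colon\N\to\C$ \emph{admissible} if $|g|\le1$ and
$$\mathcal M(g;R):=\inf_{|t|\le R}\ \sum_{p\le R}\frac{1-\mathrm{Re}\big(g(p)p^{-it}\big)}{p}\longrightarrow\infty\qquad\text{as }R\to\infty.$$
The M\"obius and Liouville functions are admissible \cite[Section 1]{MRT}.

\begin{Definition}\label{def:short}
For a topological dynamical system $(X,T)$ and $f\in C(X)$, put
$$\Sigma_H(f;n):=\sup_{x\in X}\big|\E_{h\in[H]}\,g(n+h)f(T^hx)\big|.$$
We say that $(X,T)$ is \emph{$g$-disjoint on short intervals} if
$$\lim_{H\to\infty}\ \sup_{N\ge H}\ \E_{n\in[N]}\Sigma_H(f;n)=0\qquad\text{for every }f\in C(X).$$
\end{Definition}

A long average is an average of short ones, up to boundary terms. Hence, for $g=\mob$, this property implies the strong MOMO property, and it implies \eqref{eq:sarnak} uniformly in $x$.

Our first result extends Theorem A to short intervals.

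\begin{Theorem}\label{thm:compact}
Let $G$ be a connected semisimple Lie group, $\Gamma$ a cocompact lattice in $G$, and $(u_t)$ a unipotent one-parameter subgroup of $G$. Then $(G/\Gamma,u_1)$ is $g$-disjoint on short intervals for every admissible $g$.
\end{Theorem}

No ergodicity is assumed. The system may have uncountably many ergodic measures, in which case \cite{FH} does not apply even to logarithmic averages. Our second result concerns models and allows every lattice.

\begin{Theorem}\label{thm:models}
Let $G$ be a connected semisimple Lie group and $\Gamma$ a lattice in $G$. Let $(u_t)$ be a unipotent one-parameter subgroup that is ergodic for the Haar measure $m$ on $G/\Gamma$. Let $(Y,S)$ be a uniquely ergodic system which, with its invariant measure, is a measure-theoretic factor of $(G/\Gamma,m,u_1)$. Then $(Y,S)$ is $g$-disjoint on short intervals for every admissible $g$.

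In particular, Sarnak's conjecture holds for every uniquely ergodic model of a horocycle map.
\end{Theorem}

Both theorems come from a statement about general flows. We call a continuous flow $(T_t)$ on a compact metric space $X$ \emph{non-resonant} if, for all $a,b\in\N$, no ergodic invariant measure of the flow $(T_{at}\times T_{bt})$ on $X\times X$ has a non-zero rational eigenvalue.

\begin{Theorem}\label{thm:flows}
If $(T_t)$ is a non-resonant flow on $X$, then $(X,T_1)$ is $g$-disjoint on short intervals for every admissible $g$.
\end{Theorem}

\subsection{Overview of the proof}

We have to show that $g$ is orthogonal to a function $F$ on $(0,\infty)$ obtained by gluing long orbit segments of the flow. For Ces\`aro averages, K\'atai's argument compares $F(pn)$ and $F(qn)$ for primes $p,q$ of about the same size. These correlations need not be small. For the horocycle flow, the segment used near $qn$ may be the geodesic translate by $\log(q/p)$ of the segment used near $pn$.

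Our strategy has a parallel in Charamaras, Koutsogiannis and Tsinas \cite[Section 3]{CKT}. In their work on multiplicative actions they also meet Ces\`aro averages whose prime dilates correlate. They keep K\'atai's argument as an inequality, and they make it effective through a \emph{stability} property that lets them move between scales. Their averages do not change when the range of summation is multiplied by a constant. Our property is a different one: the averages of $F(an)\overline{F(bn)}$ do not change when the integers are replaced by the real line. Their products of several primes will not be needed.

The argument has three steps.

i) By stability, the right side of K\'atai's inequality becomes a norm in $L^2(dy/y)$, where dilations are \emph{unitary}. We enlarge $F$ to a space $\CV$ closed under rational dilations. Correlation with $g$ is then represented locally by a vector $v$ in the completion of $\CV$. K\'atai's inequality shows that $v=0$ if $Q_iv\to0$, where $Q_i$ averages dilations over a narrow block of primes.

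ii) The operator $Q_i$ is normal, so we may estimate $Q_i^*v$ instead. This reverses the direction of the dilations. We are led to sums of $g$ over the multiples of the primes in the block, against a weight that is almost constant on \emph{long} intervals. These multiples are sparse, but the power saving in the estimates of \cite{MR,MRT} makes up for that.

iii) Stability holds when the joinings of the flow, run at two rational speeds, have no non-zero rational eigenvalue. For unipotent flows this follows from Ratner's theorem.

Ratner's theorem is also the dynamical input in \cite{BSZ,Peckner}. There it serves to exclude non-product joinings, whereas we allow them. The transfer between models (Lemma \ref{lem:transfer}) is a version of a result of \cite{AKLR}.

\subsection{Open problems}

Theorem \ref{thm:compact} does not cover non-uniform lattices. Closed horocycles carry circle rotations with a continuum of frequencies, so stability fails there and one meets the local Fourier uniformity problem.

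\begin{Problem}
Does Theorem \ref{thm:compact} hold for $\SL_2(\R)/\SL_2(\Z)$ and compactly supported $f$?
\end{Problem}

When $G$ has a non-trivial radical, joinings can have eigenvalues even if the flow has none.

\begin{Problem}
Does Theorem \ref{thm:models} hold for every connected Lie group $G$?
\end{Problem}

\subsection{Notation}

We write $[N]=\{1,\dots,N\}$ and $e(t)=e^{2\pi it}$, and $\Q_+$ denotes the positive rationals. The letters $p,q$ denote primes. For a finite non-empty $A\subseteq\N$, we write $\E_{n\in A}$ for the uniform average and $\E^{\log}_{n\in A}$ for the average with weights proportional to $1/n$. The space of continuous compactly supported functions on $(0,\infty)$ is denoted by $C_c$. The notation $o_i(1)$ stands for a quantity that tends to $0$ as $i\to\infty$.

\section{Background}

\subsection{Flows and their models}

A topological dynamical system is a compact metric space with a homeomorphism. A number $\theta\in\R$ is an \emph{eigenvalue} of a flow $(S_t)$ with invariant probability measure $\nu$ if some non-zero $\xi\in L^2(\nu)$ satisfies $\xi\circ S_t=e(\theta t)\xi$ for every $t$. In that case $\theta$ is also an eigenvalue of some ergodic component of $\nu$.

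\begin{Theorem}[\cite{DE}]\label{thm:DE}
Every ergodic measure-preserving flow on a standard probability space is isomorphic to a uniquely ergodic continuous flow on a compact metric space.
\end{Theorem}

\subsection{Unipotent flows}

A one-parameter subgroup $(\exp tW)$ of a Lie group is \emph{unipotent} if $\ad W$ is nilpotent.

\begin{Theorem}[\cite{Ratner}]\label{thm:ratner}
Let $\Gamma$ be a lattice in a connected Lie group $G$. Let $\nu$ be a probability measure on $G/\Gamma$ that is invariant and ergodic under a unipotent one-parameter subgroup $U$. Then there is a closed connected subgroup $L\supseteq U$ such that $\nu$ is $L$-invariant and is supported on a single closed $L$-orbit.
\end{Theorem}

We use the theorem of Borel and Tits on unipotent subgroups in the following form.

\begin{Theorem}[\cite{BT}]\label{thm:BT}
Let $\fr h$ be a real semisimple Lie algebra and $\fr n$ a subalgebra consisting of $\ad$-nilpotent elements. Then there is a parabolic subalgebra that contains the normalizer of $\fr n$ and whose nilradical contains $\fr n$.
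\end{Theorem}

For every parabolic subalgebra $\fr p$ there is $Z\in\fr h$, with $\ad Z$ diagonalizable over $\R$, such that $\fr p$ is the sum of the eigenspaces with eigenvalue $\le0$. Its nilradical is the sum of the eigenspaces with eigenvalue $<0$.

\subsection{Multiplicative functions in short intervals}

For large $h$, put $A_1=\exp(\sqrt{\log h})$ and $B_1=h$. For $r\ge2$, put
$$A_r=\exp\big(r^{4r}(\log B_1)^{r-1}\log A_1\big),\qquad B_r=\exp\big(r^{4r+2}(\log B_1)^r\big).$$
Let $\CS=\CS(h,R)$ be the set of positive integers that have a prime factor in $[A_r,B_r]$ for every $r$ with $B_r\le\exp(\sqrt{\log R})$. Since $\log A_r/\log B_r=r^{-2}(\log h)^{-1/2}$, the upper bound sieve gives
\begin{equation}\label{eq:sieve}
\#\{n\le R':n\notin\CS\}\ll R'(\log h)^{-1/2}\qquad\text{for }R'\ge\sqrt R.
\end{equation}
The next statement is \cite[Theorem A.2]{MRT} with $\eta=1/12$, after letting the scale tend to infinity. For the M\"obius and Liouville functions it also follows from \cite[Theorem 3]{MR} and the prime number theorem.

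\begin{Theorem}[\cite{MR,MRT}]\label{thm:MRT}
Let $g$ be admissible and let $h$ exceed a suitable absolute constant. Then
$$\limsup_{R\to\infty}\frac1R\int_R^{2R}\Big|\frac1h\sum_{\substack{y<m\le y+h\\ m\in\CS(h,R)}}g(m)\Big|^2dy\ll\frac{(\log h)^{1/3}}{A_1^{1/12}},$$
with an absolute implied constant.
\end{Theorem}

Finally, we split the primes into narrow blocks. Put
$$P_i=e^{\sqrt i},\qquad \CP_i=\{p:P_i<p\le P_{i+1}\},\qquad \kappa_i=\sum_{p\in\CP_i}\frac1p,\qquad h_i=P_i^{1/2}.$$
Then $P_{i+1}/P_i\to1$, and the prime number theorem with its classical error term gives $\kappa_i\sim1/(2i)$. We only consider $i$ so large that $\CP_i\neq\emptyset$.

\section{Preparatory lemmas}

\subsection{An orthogonality criterion for stable sequences}

\begin{Definition}\label{def:stable}
Let $N_j\to\infty$ be positive integers. A sequence of functions $F_j\colon(0,\infty)\to\C$ is \emph{stable at the scales $(N_j)$} if it is uniformly bounded and uniformly equicontinuous, and if
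\begin{equation}\label{eq:stable}
\frac1{N_j}\sum_{n\in\N}\chi\Big(\frac n{N_j}\Big)F_j(an)\overline{F_j(bn)}-\frac1{N_j}\int_0^\infty\chi\Big(\frac y{N_j}\Big)F_j(ay)\overline{F_j(by)}\,dy\longrightarrow0
\end{equation}
for all $a,b\in\Q_+$ and $\chi\in C_c$.
\end{Definition}

\begin{Proposition}\label{prop:criterion}
If $(F_j)$ is stable at the scales $(N_j)$ and $g$ is admissible, then
$$\lim_{j\to\infty}\E_{n\in[N_j]}\,g(n)F_j(n)=0.$$
\end{Proposition}

\begin{Remark}
Nothing is assumed about the size of the correlations in \eqref{eq:stable}. The condition itself cannot be dropped, as the piecewise linear interpolation of $\mob$ shows.
\end{Remark}

We fix an admissible $g$ for the rest of the paper. The proof of the proposition occupies this section.

\subsection{Short sums over multiples of a block of primes}

Let $\omega_i(m)$ be the number of distinct primes of $\CP_i$ that divide $m$, and put
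$$c_i(m):=\frac1{\kappa_i}\sum_{\substack{p\in\CP_i\\ p\mid m}}g(p)\,g(m/p).$$
For every $R>0$ we have
\begin{equation}\label{eq:mass}
\sum_{m\le R}|c_i(m)|\le\frac1{\kappa_i}\sum_{m\le R}\omega_i(m)\le R.
\end{equation}

\begin{Lemma}\label{lem:short}
We have
$$\lim_{i\to\infty}\limsup_{R\to\infty}\frac1R\int_R^{2R}\Big|\frac1{h_i}\sum_{y<m\le y+h_i}c_i(m)\Big|\,dy=0.$$
\end{Lemma}

\begin{proof}
For a sequence $b$, let $\|b\|_R$ denote the normalized integral in the statement with $b$ in place of $c_i$. This is a seminorm, and $\|b\|_R\le R^{-1}\sum_{m\le3R}|b(m)|$ when $R\ge h_i$.

Let $g_i(m)=g(m)\mathbf 1_{\omega_i(m)=0}$. This function is multiplicative. It is admissible, because it agrees with $g$ at all but finitely many primes.

We first compare $\kappa_ic_i$ with $g-g_i$. They agree at $m$ unless $pq\mid m$ for some $p,q\in\CP_i$, possibly equal. In that case they differ by at most
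$$\omega_i(m)+1\le2\,\#\{(p,q)\in\CP_i^2:pq\mid m\}.$$
Hence $\|\kappa_ic_i-(g-g_i)\|_R\le6\kappa_i^2$.

Next let $\CS=\CS(h_i,R)$. If $g(m)\ne g_i(m)$ and $m\notin\CS$, then $m=pn$ with $p\in\CP_i$ and $n\notin\CS$, since $\CS$ is closed under taking multiples. For large $R$, \eqref{eq:sieve} therefore gives
$$\|(g-g_i)\mathbf 1_{\N\setminus\CS}\|_R\le\frac1R\sum_{p\in\CP_i}\#\{n\le3R/p:n\notin\CS\}\ll\kappa_i(\log h_i)^{-1/2}.$$

Lastly, we apply Theorem \ref{thm:MRT} and the Cauchy--Schwarz inequality to each of $g\mathbf 1_\CS$ and $g_i\mathbf 1_\CS$. Combining the three estimates, we obtain
$$\limsup_{R\to\infty}\|c_i\|_R\ll\kappa_i+(\log h_i)^{-1/2}+\kappa_i^{-1}(\log h_i)^{1/6}\exp\big(-\tfrac1{24}\sqrt{\log h_i}\big).$$
Since $\kappa_i\sim1/(2i)$ and $\log h_i=\sqrt i/2$, the right side tends to $0$.
\end{proof}

\subsection{A space closed under dilations}

Let $(F_j)$ be stable at the scales $(N_j)$. Fix a non-principal ultrafilter on $\N$, and write $\lim_j$ for limits along it. Let $\CV$ be the linear span of the sequences $V=(V_j)$ of the form
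$$V_j(y)=\chi(y/N_j)F_j(ay),\qquad \chi\in C_c,\ a\in\Q_+.$$
Every element of $\CV$ is uniformly bounded and uniformly equicontinuous. We say that $V$ has \emph{width at most $w$} if, for some $c>0$, each $V_j$ is supported in $[cN_j,e^wcN_j]$. Every element of $\CV$ has finite width. For $V,W\in\CV$, put
$$\langle V,W\rangle=\lim_j\int_0^\infty V_j(y)\overline{W_j(y)}\,\frac{dy}y,\qquad \Lambda(V)=\lim_j\sum_{n\in\N}\frac{g(n)V_j(n)}n.$$
Let $\mathcal H$ be the Hilbert space obtained from $\CV$ by dividing out the null vectors and completing.

For $\chi\in C_c$, let $\chi V$ denote the sequence $(\chi(y/N_j)V_j(y))_j$. It lies in $\CV$, and $\|\chi V\|\le\|\chi\|_\infty\|V\|$. For $\rho\in\Q_+$, the dilation $(D_\rho V)_j(y)=V_j(\rho y)$ preserves $\CV$ and extends to a unitary operator on $\mathcal H$. These operators commute, so
$$Q_i:=\E^{\log}_{p\in\CP_i}\,g(p)D_p$$
is a normal contraction of $\mathcal H$. Its adjoint is $Q_i^*=\E^{\log}_{q\in\CP_i}\overline{g(q)}D_{1/q}$, and both operators preserve $\CV$.

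The next lemma is the quantitative form of K\'atai's argument that we need. It is the only place where \eqref{eq:stable} is used.

\begin{Lemma}\label{lem:katai}
Let $V\in\CV$ have width at most $w$. Then
\begin{align}
|\Lambda(V)|&\le\sqrt w\,\|V\|,\label{eq:bounded}\\
|\Lambda(V)|&\le\sqrt{w+1}\ \limsup_{i\to\infty}\|Q_iV\|.\label{eq:katai}
\end{align}
\end{Lemma}

\begin{proof}
The function $|V_j(y)|^2/y$ is a fixed finite linear combination of functions of the form $N_j^{-1}\chi(y/N_j)F_j(ay)\overline{F_j(by)}$. So \eqref{eq:stable} gives
$$\lim_j\sum_n\frac{|V_j(n)|^2}n=\|V\|^2.$$
The sum of $1/n$ over $[cN_j,e^wcN_j]$ tends to $w$, and \eqref{eq:bounded} follows from the Cauchy--Schwarz inequality.

For \eqref{eq:katai}, fix $i_0<i_1$. Put $\mathcal L=\sum_{i_0\le i\le i_1}\kappa_i$ and $\omega=\sum_{i_0\le i\le i_1}\omega_i$. The function $\omega$ is periodic, with mean $\mathcal L$ and variance at most $\mathcal L$. Hence
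$$\Lambda(V)=\frac1{\mathcal L}\lim_j\sum_n\frac{\omega(n)g(n)V_j(n)}n+O_V(\mathcal L^{-1/2}).$$
We have $g(pm)=g(p)g(m)$ unless $p\mid m$. So for each prime $p$,
$$\lim_j\sum_{n:\,p\mid n}\frac{g(n)V_j(n)}n=\frac{g(p)}p\Lambda(D_pV)+O_V(p^{-2}).$$
Summing over $p$, we get, provided $\mathcal L\ge1$,
$$\Lambda(V)=\frac1{\mathcal L}\sum_{i_0\le i\le i_1}\kappa_i\,\Lambda(Q_iV)+O_V(\mathcal L^{-1/2}).$$
Since $P_{i+1}/P_i<e$, the width of $Q_iV$ is at most $w+1$. Thus $|\Lambda(Q_iV)|\le\sqrt{w+1}\,\|Q_iV\|$ by \eqref{eq:bounded}. Now let $i_1\to\infty$, so that $\mathcal L\to\infty$, and then let $i_0\to\infty$.
\end{proof}

We next apply $Q_i$ to a function that has first been stretched by $Q_i^*$.

\begin{Lemma}\label{lem:up}
For every $V\in\CV$ and $\chi\in C_c$, we have $\lim_{i\to\infty}\Lambda(\chi\,Q_iQ_i^*V)=0$.
\end{Lemma}

\begin{proof}
Constants and error terms in this proof may depend on $V$ and $\chi$. Put $R_j=P_iN_j$ and $W=Q_i^*V$, so that
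$$W_j(y)=\E^{\log}_{q\in\CP_i}\,\overline{g(q)}\,V_j(y/q).$$
These functions are bounded, and supported in $[cR_j,CR_j]$, with constants independent of $i$ and $j$. If $|y-y'|\le h_i$ and $q\in\CP_i$, then $|y/q-y'/q|\le P_i^{-1/2}$. By equicontinuity,
\begin{equation}\label{eq:slow}
|W_j(y)-W_j(y')|=o_i(1)\qquad\text{whenever }|y-y'|\le h_i,
\end{equation}
uniformly in $j,y,y'$. The substitution $m=pn$ gives
$$\Lambda(\chi\,Q_iW)=\lim_j\sum_m\frac{W_j(m)}m\cdot\frac1{\kappa_i}\sum_{\substack{p\in\CP_i\\p\mid m}}g(p)g(m/p)\,\chi\Big(\frac m{pN_j}\Big).$$
Since $p/P_i\to1$, replacing $\chi(m/(pN_j))$ by $\chi(m/R_j)$ costs $o_i(1)$, by \eqref{eq:mass}. Therefore
$$\Lambda(\chi\,Q_iW)=\lim_j\frac1{R_j}\sum_mK_j(m)c_i(m)+o_i(1),\qquad K_j(y):=\frac{R_j}y\,\chi\Big(\frac y{R_j}\Big)W_j(y).$$
The functions $K_j$ are bounded independently of $i$ and $j$, and they also satisfy \eqref{eq:slow}, because $h_i/R_j\le P_i^{-1/2}$. By \eqref{eq:mass} again, we may replace $K_j(m)$ by its mean over $[m-h_i,m]$ at a further cost of $o_i(1)$. This yields
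$$|\Lambda(\chi\,Q_iW)|\ll\lim_j\frac1{R_j}\int_{cR_j}^{CR_j}\Big|\frac1{h_i}\sum_{y<m\le y+h_i}c_i(m)\Big|\,dy+o_i(1).$$
The range of integration is covered by boundedly many dyadic intervals, so Lemma \ref{lem:short} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Fix $\chi\in C_c$, supported in $[c,e^wc]$, say. Then $\chi V$ has width at most $w$ for every $V\in\CV$. By \eqref{eq:bounded}, the functional $V\mapsto\Lambda(\chi V)$ is bounded, so there is $v\in\mathcal H$ with
$$\Lambda(\chi V)=\langle V,v\rangle\qquad\text{for all }V\in\CV.$$
We show that $v=0$.

Lemma \ref{lem:up} says that $\langle Q_iQ_i^*V,v\rangle\to0$ for every $V\in\CV$. The operators $Q_iQ_i^*$ are contractions and $\CV$ is dense, so the same holds with $v$ in place of $V$. By normality,
\begin{equation}\label{eq:Qv}
\|Q_iv\|^2=\|Q_i^*v\|^2=\langle Q_iQ_i^*v,v\rangle\longrightarrow0.
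\end{equation}

Now let $V\in\CV$, and put $\chi_i(t)=\chi(P_it)$. The sequence $Q_i(\chi V)-\chi_i\,Q_iV$ has width bounded independently of $i$. Its supremum norm is $o_i(1)$, since $\chi$ is uniformly continuous and $p/P_i\to1$ for $p\in\CP_i$. Hence
$$\|Q_i(\chi V)\|\le\|\chi\|_\infty\|Q_iV\|+o_i(1).$$
Applying \eqref{eq:katai} to $\chi V$ and then using \eqref{eq:Qv}, we find that
$$|\langle V,v\rangle|\le\sqrt{w+1}\,\|\chi\|_\infty\limsup_{i\to\infty}\|Q_iV\|\le\sqrt{w+1}\,\|\chi\|_\infty\|V-v\|.$$
Letting $V\to v$ gives $v=0$.

Take $V_j(y)=\chi'(y/N_j)F_j(y)$, where $\chi'\in C_c$ satisfies $\chi'(t)=t$ on the support of $\chi$. Then
$$\lim_j\frac1{N_j}\sum_n\chi(n/N_j)g(n)F_j(n)=\Lambda(\chi V)=0.$$
This holds for every $\chi\in C_c$. Approximating $\mathbf 1_{(0,1]}$ from below, we get $\lim_j\E_{n\in[N_j]}g(n)F_j(n)=0$. The ultrafilter was arbitrary, so the ordinary limit exists and equals $0$.
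\end{proof}

\section{Disjointness for flows}

\subsection{Orbit segments are stable}

\begin{Lemma}\label{lem:sampling}
Let $(T_t)$ be a non-resonant flow on $X$. Let $a,b\in\Q_+$ and $S_t=T_{at}\times T_{bt}$. Then for every $\Phi\in C(X\times X)$,
$$\lim_{L\to\infty}\ \sup_{z\in X\times X}\Big|\frac1L\sum_{n=0}^{L-1}\Phi(S_nz)-\frac1L\int_0^L\Phi(S_tz)\,dt\Big|=0.$$
\end{Lemma}

\begin{proof}
Multiplying $a$ and $b$ by a common denominator preserves the invariant measures of the flow and multiplies the eigenvalues by an integer. So no invariant probability measure of $(S_t)$, ergodic or not, has a non-zero rational eigenvalue.

Let $\sigma$ be an $S_1$-invariant probability measure. For $k\in\Z$, put
$$\sigma_k=\int_0^1e(kt)\,(S_t)_*\sigma\,dt.$$
Then $\sigma_0$ is invariant under the flow, $|\sigma_k|\le\sigma_0$, and $(S_s)_*\sigma_k=e(-ks)\sigma_k$. So the density $\xi=d\sigma_k/d\sigma_0$ satisfies $\xi\circ S_s=e(ks)\xi$, and it must vanish if $k\ne0$. Thus the continuous $1$-periodic function $t\mapsto\int\Phi\circ S_t\,d\sigma$ has no non-zero frequencies, and it is constant.

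It follows that the continuous function $\Psi=\Phi-\int_0^1\Phi\circ S_t\,dt$ has integral $0$ against every $S_1$-invariant measure. Its Birkhoff averages under $S_1$ therefore tend to $0$ uniformly, and these averages are the differences in the statement.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flows}]
Suppose that the conclusion fails for some $f\in C(X)$ with $|f|\le1$. Then there are $\delta>0$ and integers $N_j\ge H_j\to\infty$ such that $\E_{n\in[N_j]}\Sigma_{H_j}(f;n)\ge\delta$. By the pigeonhole principle, there is a set $I_j$, consisting of the elements of $[N_j]$ in one residue class modulo $H_j$, such that
$$\sum_{n\in I_j}H_j\,\Sigma_{H_j}(f;n)\ge\delta N_j.$$
For $n\in I_j$, choose $x_{j,n}\in X$ and a complex number $\varepsilon_{j,n}$ of modulus $1$ with
$$\varepsilon_{j,n}\sum_{h\in[H_j]}g(n+h)f(T_hx_{j,n})=H_j\,\Sigma_{H_j}(f;n).$$
Define
$$F_j(n+s)=\varepsilon_{j,n}\min\{1,s,H_j-s\}\,f(T_sx_{j,n})\qquad(n\in I_j,\ 0\le s\le H_j),$$
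and let $F_j=0$ elsewhere. The support of $F_j$ lies in $(0,2N_j]$. The factor $\min\{1,s,H_j-s\}$ affects only one term in each of at most $2N_j/H_j$ blocks, so
\begin{equation}\label{eq:large}
\big|\E_{m\in[2N_j]}\,g(m)F_j(m)\big|\ge\frac\delta2-\frac1{H_j}.
\end{equation}

We check that $(F_j)$ is stable at the scales $(2N_j)$. It is bounded by $1$. It is uniformly equicontinuous because $\sup_x|f(T_sx)-f(x)|\to0$ as $s\to0$.

Fix $a,b\in\Q_+$, $\chi\in C_c$ and $L\in\N$, and partition $[0,\infty)$ into the intervals $J=[kL,(k+1)L)$. Call $J$ \emph{bad} if $aJ$ or $bJ$ comes within distance $1$ of an endpoint of a block $[n,n+H_j]$, $n\in I_j$. The bad intervals have total length $O_{a,b}(LN_j/H_j)=o(N_j)$.

On any other interval, $F_j(ay)\overline{F_j(by)}$ either vanishes or equals $\varepsilon\,\Phi(S_{y-kL}z)$. Here $\Phi=f\otimes\overline f$, the flow $(S_t)$ is as in Lemma \ref{lem:sampling}, and $z\in X\times X$ and $|\varepsilon|=1$ depend on $J$. Moreover, $\chi(y/(2N_j))$ is constant on $J$ up to an error that tends to $0$ uniformly as $j\to\infty$. So the upper limit of the absolute value of the difference in \eqref{eq:stable} is at most $O_\chi(1)$ times the supremum in Lemma \ref{lem:sampling}. Letting $L\to\infty$ proves stability.

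Now \eqref{eq:large} contradicts Proposition \ref{prop:criterion}.
\end{proof}

\subsection{Joinings of unipotent flows}

\begin{Lemma}\label{lem:joinings}
Let $G$ be a connected semisimple Lie group, $\Gamma$ a lattice, $X=G/\Gamma$, and $(u_t)$ a unipotent one-parameter subgroup. Let $a,b\in\N$, and let $\nu$ be an ergodic invariant probability measure for the flow $(u_{at},u_{bt})$ on $X\times X$. Suppose that one of the following holds:
\begin{enumerate}
\item both marginals of $\nu$ are the Haar measure;
\item $X$ is compact.
\end{enumerate}
Then $\nu$ has no non-zero eigenvalue.
\end{Lemma}

\begin{proof}
Let $\fr g$ be the Lie algebra of $G$ and let $\fr h=\fr g\oplus\fr g$. Write $(u_{at},u_{bt})=\exp(tW)$, where $W\in\fr h$ is $\ad$-nilpotent. We may assume that $W\ne0$. By Theorem \ref{thm:ratner}, $\nu$ is invariant under a closed connected subgroup $L$ of $G\times G$ and is supported on a closed orbit $Lz$. The Lie algebra $\fr l$ of $L$ contains $W$. Let $\fr r$ be the radical of $\fr l$.

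We claim that $W$ lies in a semisimple subalgebra $\fr s$ of $\fr l$. Granting this, the Jacobson--Morozov theorem gives $Z_0\in\fr s$ with $[Z_0,W]=2W$. The maps $\exp(sZ_0)$ preserve $\nu$. If $\xi$ is an eigenfunction with eigenvalue $\theta$, then $\xi\circ\exp(sZ_0)$ is an eigenfunction with eigenvalue $e^{2s}\theta$. For $\theta\neq0$ these are uncountably many pairwise orthogonal non-zero vectors in the separable space $L^2(\nu)$, which is impossible. It remains to prove the claim.

\emph{Case 1.} Each of the two projections of $Lz$ to $X$ has full Haar measure. Hence $\fr l$ projects onto $\fr g$ in each coordinate. The images of $\fr r$ are then solvable ideals of $\fr g$, so they vanish. Thus $\fr r=0$, and we take $\fr s=\fr l$.

\emph{Case 2.} Let $\fr n$ be the set of elements of $\fr r$ that act nilpotently on $\fr h$. By Lie's theorem, $\fr n$ is a subspace. It contains $[\fr l,\fr r]$, which acts nilpotently in every finite-dimensional representation of $\fr l$. So $\fr n$ is an ideal of $\fr l$.

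Suppose that $\fr n\ne0$. By Theorem \ref{thm:BT}, $\fr l$ lies in a parabolic subalgebra $\fr p$ whose nilradical contains $\fr n$. Choose $Z$ as described after that theorem, and put $d_s=\exp(sZ)$. As $s\to+\infty$, the maps $\Ad(d_s)$ stay bounded on $\fr l$ and tend to $0$ on $\fr n$. Hence the Jacobian $J(s)$ of $\Ad(d_s)|_{\fr l}$, with respect to a fixed inner product on $\fr h$, tends to $0$.

Identify each tangent space of $X\times X$ with $\fr h$ through the left action. This gives a Riemannian metric, and in these coordinates the derivative of translation by $d_s$ is $\Ad(d_s)$. The orbit $Lz$ is a compact submanifold, and
$$\mathrm{vol}(d_sLz)=J(s)\,\mathrm{vol}(Lz)\longrightarrow0.$$
On the other hand, $X\times X$ is compact. So there is $r>0$ such that, for every $z'\in X\times X$, the map $W'\mapsto\exp(W')z'$ embeds the $r$-ball of $\fr h$ with uniformly bounded distortion. The set $d_sLz$ contains the image of the $r$-ball of $\Ad(d_s)\fr l$ under this map with $z'=d_sz$. Its volume is therefore bounded below, a contradiction.

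Thus $\fr n=0$. Then $[\fr l,\fr r]=0$, so $\fr l=\fr s\oplus\fr r$ with $\fr s$ semisimple and $\fr r$ central. Write $W=W_{\fr s}+W_{\fr r}$. Since $W$ acts nilpotently on $\fr s$, the element $W_{\fr s}$ is nilpotent in $\fr s$. It therefore acts nilpotently in every finite-dimensional representation of $\fr s$, in particular on $\fr h$. As $W_{\fr s}$ commutes with $W$, the difference $W_{\fr r}$ also acts nilpotently on $\fr h$. So $W_{\fr r}\in\fr n=0$, and the claim follows.
\end{proof}

\subsection{Changing the model}

\begin{Lemma}[{Cf.\ \cite{AKLR}}]\label{lem:transfer}
Let $(X,T)$ be $g$-disjoint on short intervals, and let $\nu$ be a $T$-invariant probability measure. Let $(Y,S)$ be uniquely ergodic with invariant measure $\nu'$. If $(Y,\nu',S)$ is a measure-theoretic factor of $(X,\nu,T)$, then $(Y,S)$ is $g$-disjoint on short intervals.
\end{Lemma}

\begin{proof}
Let $\pi\colon X\to Y$ be the factor map, and fix $\phi\in C(Y)$ and $\varepsilon>0$. Choose $f\in C(X)$ with $\|\phi\circ\pi-f\|_{L^1(\nu)}\le\varepsilon$. Then fix $H$ such that $\E_{n\in[N]}\Sigma_H(f;n)\le\varepsilon$ for all $N\ge H$. The function
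$$\Delta(y)=\min_{x\in X}\ \E_{h\in[H]}|\phi(S^hy)-f(T^hx)|$$
is continuous on $Y$, and $\int\Delta\,d\nu'=\int\Delta\circ\pi\,d\nu\le\varepsilon$. By unique ergodicity, for all large $L$ we have $\E_{l\in[L]}\Delta(S^ly)\le2\varepsilon$ for every $y\in Y$.

Averaging over an additional shift $h\in[H]$, we get
\begin{align*}
\big|\E_{l\in[L]}\,g(n+l)\phi(S^ly)\big|
&\le\E_{l\in[L]}\big|\E_{h\in[H]}\,g(n+l+h)\phi(S^hS^ly)\big|+O_\phi(H/L)\\
&\le\E_{l\in[L]}\Sigma_H(f;n+l)+2\varepsilon+O_\phi(H/L).
\end{align*}
Take the supremum over $y$ and average over $n\in[N]$, where $N\ge L\ge H$. This gives
$$\E_{n\in[N]}\Sigma_L(\phi;n)\le2\,\E_{n\in[2N]}\Sigma_H(f;n)+2\varepsilon+O_\phi(H/L)\le4\varepsilon+O_\phi(H/L).$$
Now let $L\to\infty$ and then $\varepsilon\to0$.
\end{proof}

\subsection{The proofs of Theorems \ref{thm:compact} and \ref{thm:models}}

\begin{proof}[Proof of Theorem \ref{thm:compact}]
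By case (2) of Lemma \ref{lem:joinings}, the flow $(u_t)$ on $G/\Gamma$ is non-resonant. So Theorem \ref{thm:flows} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:models}]
By Theorem \ref{thm:DE}, the flow $(G/\Gamma,m,(u_t))$ is isomorphic to a uniquely ergodic continuous flow $(X,\nu,(T_t))$ on a compact metric space. Let $a,b\in\N$. Any ergodic invariant measure of $(T_{at}\times T_{bt})$ has both marginals equal to $\nu$. The isomorphism therefore carries it to an ergodic invariant measure of $(u_{at},u_{bt})$ with Haar marginals and the same eigenvalues. By case (1) of Lemma \ref{lem:joinings}, the flow $(T_t)$ is non-resonant.

Theorem \ref{thm:flows} shows that $(X,T_1)$ is $g$-disjoint on short intervals. Since $(Y,S)$ is a measure-theoretic factor of $(X,\nu,T_1)$, Lemma \ref{lem:transfer} gives the same for $(Y,S)$. The last assertion is the case $G=\SL_2(\R)$ and $g=\mob$, as horocycle flows are ergodic.
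\end{proof}

\end{document}
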